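\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\d}{\,\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Quasilinear systems beyond the variational setting]{Quasilinear systems beyond the variational setting: energy estimates, global existence, and partial regularity in the full subcritical regime}
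\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the fully coupled system $\mathrm du=\div(a(u)\nabla u)\d t+\mathrm dW$ on the torus, where $a$ is smooth and uniformly elliptic but has no further structure. The variational approach requires $W$ to take values in $L^2$. We prove an energy estimate, uniform in the noise cutoff, for every homogeneous and reflection invariant Wiener process in $H^{-s}$ with $s<1$. This is the full subcritical regime, and it contains space-time white noise on the circle.

We deduce that global weak solutions exist for all initial data in $L^2$, although such systems can form singularities. The solutions are limits of approximations without counterterms and are H\"older continuous outside a closed set of parabolic codimension at least two. For H\"older data they do not depend on the approximation up to the first singular time.
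\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the global theory of the quasilinear system
\begin{equation}\label{QL}\tag{QL}
\left\{\begin{aligned}
\mathrm du&=\big[\div\big(a(u)\nabla u+\Phi(u)\big)+\phi(u)\big]\d t+\mathrm dW&&\text{on }D=(0,T)\times\T^d,\\
u(0)&=u_0.
\end{aligned}\right.
\end{equation}
Here $u$ takes values in $\R^N$, and $d,N\ge1$ and $T<\infty$ are arbitrary.

\begin{ass}\label{ass}
\begin{enumerate}
\item The maps $a\colon\R^N\to\mathcal L(\R^{N\times d})$, $\Phi\colon\R^N\to\R^{N\times d}$ and $\phi\colon\R^N\to\R^N$ are bounded together with all their derivatives. There is $\lambda>0$ such that $a(y)\zeta\cdot\zeta\ge\lambda|\zeta|^2$ for all $y$ and $\zeta$.
\item For some $\alpha\in(0,1)$, $W$ is a Wiener process in $H^{\alpha-1}(\T^d;\R^N)$. Its law is invariant under all maps $x\mapsto x_0-x$, and hence under translations.
\end{enumerate}
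\end{ass}

Space-time white noise in $d=1$ satisfies (2) for all $\alpha<1/2$. The range of $\alpha$ is optimal up to the endpoint, since for noise outside $H^{-1}$ even the heat equation has no $L^2$-valued solution.

If $W$ takes values in $L^2$, then \eqref{QL} belongs to the variational setting on $(H^1,L^2,H^{-1})$, and It\^o's formula gives
\begin{equation}\label{classical}
\E\sup_{t\le T}\|u(t)\|_{L^2}^2+\E\int_0^T\|\nabla u\|_{L^2}^2\d t\lesssim 1+\|u_0\|_{L^2}^2+\E\|W(1)\|_{L^2}^2 .
\end{equation}
For systems little else is available. There is no maximum principle, and without noise smooth solutions can become discontinuous in finite time \cite{SJ,Mooney}. The linear De Giorgi--Nash--Moser theory fails even for $d=1$ \cite{AEK}. Global solutions are therefore built from bounds such as \eqref{classical} by compactness; see \cite{DHV} for scalar equations and \cite{DHJKN} for systems with an entropy. Our starting point is the work of Bechtel and Veraar \cite{BV}. They improve \eqref{classical} to an exponent $p>2$, derive a universal compactness theorem, and construct global weak solutions of symmetric systems with gradient noise. Further results on uniqueness, regularity and singular times are in \cite{BT,ASV,Agresti}. The existence proofs rely on noise of finite energy.

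Under Assumption \ref{ass} both sides of \eqref{classical} are in general infinite. The expected H\"older exponent of $u$ is just below $\alpha$, so for $\alpha\le1/2$ the product $a(u)\nabla u$ is not even classically defined. The theory of quasilinear singular SPDEs \cite{OW,GH,OSSW,LOTT,BHK,BD} deals with such products, locally in time or under a smallness condition. Global bounds for singular equations are known in cases where blow-up can be excluded, for instance \cite{FX,HR,CFW,ES}. Convex integration gives global solutions of the three-dimensional Navier--Stokes equations with white noise \cite{HZZ}, but does not produce them as limits of the regularised equations. We know of no global result for general quasilinear systems with noise of infinite energy.

\subsection*{An energy estimate for noise of infinite energy}
Call $W$ \emph{regular} if it is in addition smooth in $x$. For a fixed path of a regular noise, an \emph{energy solution} is a distributional solution in $L^2(0,T;H^1)\cap C([0,T];L^2)$. We write $C^\beta$ for the parabolic H\"older space. By the \emph{data} we mean $d,N,T,\alpha,\lambda$, the exponent $\beta$ below, the bounds in Assumption \ref{ass}(1), and an upper bound for $\E\|W(1)\|_{H^{\alpha-1}}^2$.

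\begin{theorem}[Uniform energy estimate]\label{thm:energy}
Suppose that Assumption \ref{ass} holds, that $W$ is regular, and that $\beta\in(0,\alpha)$. There are $c,C>0$ depending only on the data and a random variable $\mathcal X\ge1$ with $\E\exp(\mathcal X^c)\le C$ such that, almost surely, every energy solution of \eqref{QL} satisfies
\begin{equation}\label{main}
\sup_{t\le T}\|u(t)\|_{L^2}+\|u\|_{L^2(0,T;H^1)+C^\beta(\overline D)}\le C\|u_0\|_{L^2}+\mathcal X .
\end{equation}
\end{theorem}

\subsection*{Global existence and partial regularity}
No counterterm is needed in \eqref{QL}, so the notion of solution is elementary.

\begin{definition}\label{def:sol}
A \emph{weak solution} of \eqref{QL} consists of a filtered probability space, a Wiener process $W$ on it with the prescribed law, and an adapted process $u$ with weakly continuous paths in $L^2$ and $u(0)=u_0$, such that the following holds. Let $\Theta$ be any smooth space-time mollifier that is supported in the unit cube and even in $x$, and put $u^\eps=\Theta_\eps*u$. Then for all $\psi\in C_c^\infty(D;\R^N)$,
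\begin{equation}\label{weak}
\int_D(u-W)\cdot\partial_t\psi-\Phi(u)\cdot\nabla\psi+\phi(u)\cdot\psi=\lim_{\eps\to0}\int_Da(u^\eps)\nabla u^\eps\cdot\nabla\psi\quad\text{in probability}.
\end{equation}
\end{definition}

A \emph{regularisation} of $W$ is a sequence $W^n$ obtained by applying even, rapidly decreasing Fourier multipliers $m_n\colon\mathbb Z^d\to[-1,1]$ with $m_n\to1$ pointwise. For regular noise, Galerkin's method and compactness provide energy solutions, both for a fixed path and as martingale solutions (cf.\ \cite{FG}).

\begin{theorem}[Weak existence and partial regularity]\label{thm:exist}
Suppose that Assumption \ref{ass} holds and let $u_0\in L^2$. Let $u^n$ be martingale energy solutions driven by a regularisation $W^n$. Then the laws of $(u^n,W^n)$ are tight on $\big(L^2(D)\cap C([0,T];H^{-1})\big)\times C([0,T];H^{\alpha-1})$, and every limit point is a weak solution of \eqref{QL}. It satisfies \eqref{main} for every $\beta<\alpha$.

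Moreover, let $\Sigma\subset D$ be the closed set of points near which $u$ is not H\"older continuous with any exponent. Almost surely, $\Sigma$ has parabolic upper Minkowski dimension at most $d$, and $u\in C^\beta_{\rm loc}(D\setminus\Sigma)$ for all $\beta<\alpha$.
\end{theorem}

The parabolic dimension of $D$ is $d+2$. For white noise on the circle it follows that the singular times have dimension at most $1/2$.

\begin{theorem}[Uniqueness up to the first singularity]\label{thm:unique}
Suppose in addition that $u_0$ is H\"older continuous. Let $u^n$ and $\tilde u^n$ be as in Theorem \ref{thm:exist}, driven by two regularisations of the same $W$, and let $(u,\tilde u)$ be a joint limit in law. Put $\tau_*=T\wedge\inf\{t:(t,x)\in\Sigma\}$, where $\Sigma$ is the singular set of $u$. Then almost surely $\tau_*>0$ and $u=\tilde u$ on $[0,\tau_*]$.
\end{theorem}

\subsection*{Method}
The proof has two parts. The first shows that wherever $u$ is flat in $C^\beta$, the flux $a(u)\nabla u$ is weakly close to a flux with constant coefficients. We use a renormalisation group with holomorphic effective functionals in the spirit of Kupiainen \cite{Kup}; see also \cite{Duch,CF}. Treating the Taylor coefficients of $a$ as free variables is borrowed from \cite{OSSW}, and the removal of counterterms by reflection symmetry is familiar from \cite{LOTT} and elsewhere. In divergence form only one term needs a probabilistic estimate at each scale, however small $\alpha$ is, so no expansion in trees is required.

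In the second part we smooth $u$ around each point at the largest scale $\rho$ on which it is flat. The smoothed function satisfies an energy inequality up to a small multiple of $\int\rho^{2\beta-2}$. An $\eps$-regularity theorem bounds this integral by the dissipation, and the two statements are proved together by induction on the scale. This combines ideas from partial regularity \cite{GG}, parabolic Lipschitz truncation \cite{KL} and large-scale regularity in homogenisation \cite{AKM}. A solution-dependent cutoff that is constant in space appears in \cite{HR}.

\subsection*{Open problems}
We treat additive noise on the torus with bounded lower order terms, so our results do not contain those of \cite{BV}. Theorem \ref{thm:unique} concerns limits of approximations and says nothing after $\tau_*$.

\begin{problem}
Does Theorem \ref{thm:energy} hold for rough multiplicative noise, or with an additional gradient noise? Does it hold on domains, where the boundary breaks the reflection symmetry?
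\end{problem}

\subsection*{Organization of the paper}
The flux estimate is stated in Section \ref{sec:flux} and proved in Section \ref{sec:rg}. Theorems \ref{thm:energy}, \ref{thm:exist} and \ref{thm:unique} are proved in Sections \ref{sec:energy}, \ref{sec:comp} and \ref{sec:unique}.

\subsection*{Notation}
\begin{itemize}
\item Constants $c$, $C$ and those in $\lesssim$ depend only on the data, unless indicated.
\item For $z=(t,x)$ put $|z|=\max\{|t|^{1/2},|x|_\infty\}$. The open balls $Q_r(z)$ of this metric are called cubes, and $Q_r=Q_r(0)$.
\item $[f]_{\beta,Q}$ is the H\"older seminorm on $Q$ in this metric, including $\beta=1$.
\item For a kernel $f$ put $f_r(t,x)=r^{-d-2}f(t/r^2,x/r)$.
\item $\cH_A=\partial_t-\div A\nabla$, and $\xi=\partial_tW$.
\end{itemize}
Besides interior estimates for constant coefficients, we use two classical facts on weak solutions of $\partial_ty=\div(b\nabla y+g)+f$ with $b$ elliptic and H\"older continuous and $f,g$ bounded \cite{DK,DZ}. First, $\nabla y\in L^q_{\rm loc}$ for all $q<\infty$. Second, if $g$ is H\"older continuous and $r\le1$, then $|\nabla y(z)|\le C_{b,f,g}(1+r^{-1}\operatorname{osc}y)$, with the oscillation taken over the past half of $Q_r(z)$.

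\section{Main estimate for the flux}\label{sec:flux}

In Sections \ref{sec:flux}--\ref{sec:energy} the noise is regular. Fix $\beta\in(0,\alpha)$ and put
\[
\mu=\tfrac14\min\{\beta,\alpha-\beta\},\qquad\gamma=\beta+\mu,\qquad\kappa=\mu^2/10,\qquad\theta=\kappa\mu .
\]
Let $Z$ solve $\partial_tZ-\Delta Z=\xi$ with $Z(0)=0$. The Fourier modes of $W$ are uncorrelated, and summing over them gives $\E|Z(z)-Z(z')|^2\lesssim|z-z'|^{2\alpha}$. By the theorems of Kolmogorov and Fernique, $\|Z\|_{C^{\beta+2\mu}(\overline D)}$ has Gaussian tails depending only on the data.

\begin{definition}
Let $r_0>0$ and let $u$ be an energy solution on a subinterval of $[0,T]$. A cube $Q_r(z)$ in its domain is \emph{flat} if $r\le r_0$ and $[u]_{\beta,Q_r(z)}\le2$. A \emph{test field} for this cube is an $\R^{N\times d}$-valued $\psi$ supported in $Q_{r/2}(z)$ with $[\psi]_1<\infty$. A path of $W$ is \emph{$(\beta,r_0)$-good} if $\|Z\|_{C^{\beta+2\mu}}\le r_0^{-\mu}$ and
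\begin{equation}\label{lin}
\Big|\int_I\int\big(a(u)-a(u(z))\big)\nabla u\cdot\psi\d x\d t\Big|\le r^{\beta+\kappa}|Q_r|\,[\psi]_1
\end{equation}
for all such $u$, all flat cubes $Q_r(z)$, all test fields and all time intervals $I$.
\end{definition}

A good path stays good when $r_0$ is decreased.

\begin{proposition}\label{prop:flux}
There is $\bar r>0$, depending only on the data, such that for $r_0\le\bar r$ each of the following holds outside an event of probability at most $C\exp(-r_0^{-\theta})$.
\begin{enumerate}
\item[(a)] The path of $W$ is $(\beta,r_0)$-good.
\item[(b)] For given $\Theta$ and $\eps$, all energy solutions, all flat cubes with $r\ge\eps^{2/3}$ and all test fields satisfy
\[
\Big|\int\big(a(u)\nabla u-a(u^\eps)\nabla u^\eps\big)\cdot\psi\Big|\lesssim_\Theta\eps^\kappa|Q_r|\,[\psi]_1 .
\]
\end{enumerate}
\end{proposition}

\section{Effective fluxes and analytic dependency}\label{sec:rg}

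\subsection{Scales and kernels}
Put $M=\lceil20/\theta\rceil$ and
\[
\ell_k=\ell_0^{(1+\kappa)^k},\qquad\sigma_k=\ell_k^{1-\theta/2},\qquad R_k=\ell_k^{1-\theta}.
\]
Thus $\ell_{k+1}\ll R_{k+1}\ll\ell_k\ll\sigma_k\ll R_k$. Implicit constants do not depend on $\ell_0$, which we take so small that they can be absorbed by the positive powers of $\ell_k$ that occur. When $k$ is fixed we write
\[
\Lambda=\ell_k,\qquad\ell=\ell_{k+1},\qquad L=\Lambda/\ell=\Lambda^{-\kappa},\qquad\tn y=[y]_1+R_k^{-1}\|y\|_\infty .
\]
In local estimates, norms on the right are taken over the cube on the left, enlarged by the range of the operation involved.

Fix $\varphi\in C_c^\infty(Q_1)$, even in $x$, with integral one and vanishing moments of orders $1,\dots,M$. The convolution product
\[
\Psi_k=\varphi_{\ell_k}*\varphi_{\ell_{k+1}}*\cdots=\varphi_{\ell_k}*\Psi_{k+1}
\]
converges in $L^1$ with uniformly bounded norm, since adding the factor $\varphi_{\ell_{i+1}}$ changes it by at most $C^{i-k+1}\ell_i^\kappa$. Hence $\Psi_k$ is even in $x$, is supported in $Q_{2\ell_k}$, has the same vanishing moments, and satisfies $\|\partial_t^i\nabla^j\Psi_k\|_{L^1}\lesssim_{i,j}\ell_k^{-2i-j}$. For $f=u$, $f=\xi$ and $f=J:=a(u)\nabla u$ we write $f_k=\Psi_k*f$. Fix $C_0$ such that $[u]_\beta\le2$ implies $[u_k]_1\le\frac12C_0\ell_k^{\beta-1}$.

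Let $\mathcal A$ be the compact convex set of real $A$ with $|A|\le\|a\|_\infty$ and $A\zeta\cdot\zeta\ge\lambda|\zeta|^2$. For complex $A$ with $\dist(A,\mathcal A)<\lambda/2$, the fundamental solution $G$ of $\cH_A$ is smooth off the origin, parabolically homogeneous of degree $-d$, even in $x$ and holomorphic in $A$, with uniform bounds. Let $\chi\in C_c^\infty(Q_1)$ be even in $x$ and equal to one near $0$, and put $\chi^r(t,x)=\chi(t/r^2,x/r)$. Then $(\chi^rG)*\cH_Ay=y-S_r*y$ for a matrix kernel $S\in C_c^\infty(Q_1)$ whose integral is the identity. So $\Gamma=(\chi^{\sigma_k}-\chi^{\ell^2})G$ satisfies
\begin{equation}\label{param}
\Gamma*\cH_Ay=S_{\ell^2}*y-S_{\sigma_k}*y .
\end{equation}

\begin{lemma}\label{lem:kernel}
We have $\tn{\Gamma*(\div g+f)}\lesssim|\log\Lambda|\,(\|g\|_\infty+\|f\|_\infty)$. If $\|Z\|_{C^{\beta+2\mu}}\le\Lambda^{-\mu}$ and $Q_{R_k}(z)\subset D$, then $\xi(z+\cdot)$ satisfies the condition
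\begin{equation}\label{noise}
\tn{\Gamma*\xi_{k+1}}\le\Lambda^{\beta-1}\quad\text{on $Q_{R_k/2}$, for all $A$ as above}.
\end{equation}
\end{lemma}

\begin{proof}
Split $\Gamma$ into $O(|\log\Lambda|)$ dyadic pieces $r^2h_r$, where $r\lesssim\sigma_k$ and $h$ lies in a bounded subset of $C_c^\infty(Q_1)$. Each piece satisfies the first bound without the logarithm. For the second, write $\xi=(\partial_t-\Delta)Z$ and put the derivatives on the wider of $h_r$ and $\Psi_{k+1}$. This gives
\[
\tn{\Gamma*\xi_{k+1}}\lesssim\Lambda^{-\mu}\sum_rr^2(r\vee\ell)^{\beta+2\mu-3}\lesssim\Lambda^{-\mu}\ell^{\beta+2\mu-1}\le\Lambda^{\beta-1+\mu-\kappa}.\qedhere
\]
\end{proof}

\subsection{A complex family of functionals}
Let $\cP_k$ be the convex set of polynomials $p\colon\C^N\to\mathcal L(\C^{N\times d})$ of degree at most $M$ with
\[
\dist(p(0),\mathcal A)<\lambda/2-\ell_k^\theta,\qquad|\partial^jp(0)|<\ell_k^{-\theta|j|}\quad(1\le|j|\le M).
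\]
It contains the Taylor polynomial $p_c$ of $a(c+\cdot)$ for every $c\in\R^N$. Consider the completion under $[\cdot]_1$ of the smooth functions $w\colon\overline Q_{R_k}\to\C^N$ with $w(0)=0$. Let $\mathcal B_k$ be the open ball of radius $C_0\ell_k^{\beta-1}$ in this separable Banach space. Write $\mathsf Rf(t,x)=f(t,-x)$.

\begin{definition}
A \emph{$k$-functional} is a bounded map $F[\xi](p,w)\in\C^{N\times d}$ that is measurable in the distribution $\xi$, depends only on its restriction to $Q_{R_k}$, is holomorphic in $(p,w)\in\cP_k\times\mathcal B_k$, and is odd:
\[
F[\mathsf R\xi](p,\mathsf Rw)=-F[\xi](p,w).
\]
We write $\|F\|$ for its supremum over all three variables, and for smooth $y$ and real $v$ we put
\begin{align*}
F\{p,y\}(z)&=F[\xi(z+\cdot)]\big(p(y(z)+\cdot),\,y(z+\cdot)-y(z)\big),\\
F\{v\}(z)&=F[\xi(z+\cdot)]\big(p_{v(z)},\,v(z+\cdot)-v(z)\big).
\end{align*}
\end{definition}

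Let $F$ be a $(k+1)$-functional and $p\in\cP_k$. Call a smooth $y$ \emph{admissible} if
\[
[y]_1\le\tfrac12C_0\ell^{\beta-1},\qquad\|y\|_\infty\le\Lambda^{\beta-2\theta}.
\]
Measure polynomials $q$ in the norm $\max_j\ell^{\theta|j|}|\partial^jq(0)|$. Then $\cP_k$ has distance at least $\Lambda^\theta/2$ from the complement of $\cP_{k+1}$, and $b\mapsto p(b+\cdot)$ has Lipschitz constant $C\Lambda^{-\theta}$ on $\{|b|\le\Lambda^\theta\}$. So $F\{p,y\}$ is defined for admissible $y$. Cauchy's estimate and $\Lambda^{-2\theta}R_k\le\ell^{1-\beta}$ give, for admissible $y,y'$,
\begin{equation}\label{cauchy}
|F\{p,y\}-F\{p,y'\}|\lesssim\|F\|\,\ell^{1-\beta}\tn{y-y'} .
\end{equation}
For real $b$ with $|b|\le\Lambda^\theta$, Taylor's formula shows that $p_{c+b}-p_c(b+\cdot)$ has norm at most $C\Lambda^{\theta M}$. Hence, for real admissible $y$,
\begin{equation}\label{taylor}
|a(c+y)-p_c(y)|\le\Lambda^{10},\qquad|F\{c+y\}-F\{p_c,y\}|\le\Lambda^{10}\|F\| .
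\end{equation}

Fix a large integer $n$. We construct $k$-functionals $E_k$, the \emph{effective fluxes}, with
\begin{equation}\label{Ebound}
\|E_k\|\le\ell_k^{\gamma-1}\qquad(k\le n),
\end{equation}
starting from $E_n=0$. Suppose that $E_{k+1}$ is given. For $p\in\cP_k$ put $A=p(0)$ and
\[
g(y)=(p(y)-A)\nabla y+E_{k+1}\{p,y\}.
\]
For admissible $y$ the first summand is bounded by $C\Lambda^{2\beta-1-2\kappa}$, and its Lipschitz constant with respect to $\tn\cdot$ is at most $C\Lambda^{\beta-2\kappa}$. Together with \eqref{cauchy} this gives
\begin{equation}\label{g}
|g(y)|\le2\ell^{\gamma-1},\qquad|g(y)-g(y')|\lesssim\Lambda^\mu\tn{y-y'} .
\end{equation}
If \eqref{noise} holds, define for $w\in\mathcal B_k$
\[
y^0=S_{\sigma_k}*w+\Gamma*\xi_{k+1},\qquad y^{i+1}=y^0+\Gamma*\div g(y^i),\qquad Y=y^M .
\]
Here $y^i$ is smooth on $Q_{R_k/2-2i\sigma_k}$, which contains $Q_{R_k/4}$. By Lemma \ref{lem:kernel} and \eqref{g},
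\begin{equation}\label{Y}
\tn{y^i}\lesssim\Lambda^{\beta-1}+|\log\Lambda|\,\ell^{\gamma-1}\lesssim\Lambda^{\beta-1}.
\end{equation}
In particular every iterate is admissible. If \eqref{noise} fails, put $Y=0$. In both cases $Y$ is holomorphic in $(p,w)$, depends only on $\xi$ in $Q_{R_k}$, and turns into $\mathsf RY$ when $\xi$ and $w$ are reflected.

For a $(k+1)$-functional $F$ put $\mathcal T_kF=(\varphi_\Lambda*F\{p,Y\})(0)$ if
\begin{equation}\label{cancel}
\sup_{p\in\cP_k}\big|(\varphi_\Lambda*F\{p,0\})(0)\big|\le L^{\beta-1}\|F\|,
\end{equation}
and $\mathcal T_kF=0$ otherwise. Conditions \eqref{noise} and \eqref{cancel} are local, reflection invariant and independent of $(p,w)$. So $\mathcal T_kF$ is a $k$-functional, and \eqref{cauchy} with $y'=0$ and \eqref{Y} give
\begin{equation}\label{contract}
\|\mathcal T_kF\|\lesssim L^{\beta-1}\|F\| .
\end{equation}
Finally, define
\[
E_k=\big(\varphi_\Lambda*[(p(Y)-A)\nabla Y]\big)(0)+\mathcal T_kE_{k+1}.
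\]
Then $\|E_k\|\lesssim\Lambda^{2\beta-1-2\kappa}+L^{-\mu}\Lambda^{\gamma-1}$, which proves \eqref{Ebound}.

\begin{lemma}\label{lem:hoeffding}
Let $F$ be a $(k+1)$-functional. Outside an event of probability $\exp(-\Lambda^{-2\theta})$, condition \eqref{cancel} holds for $\xi(z+\cdot)$ whenever $Q_{R_k}(z)\subset D$.
\end{lemma}

\begin{proof}
Fix $p$ and $z$. The field $f=F\{p,0\}$ is bounded by $\|F\|$. It is centred, since $F$ is odd and the law of $\xi$ is invariant under reflection in any point. Split the integral $\varphi_\Lambda*f(z)$ over time intervals of length $2R_{k+1}^2$. This gives $O(\Lambda^2/R_{k+1}^2)$ centred terms of size $O(\|F\|R_{k+1}^2/\Lambda^2)$. The even-numbered terms are independent, and so are the odd-numbered ones. By Hoeffding's inequality,
\[
\mathbb P\big(|\varphi_\Lambda*f(z)|>\tfrac12L^{\beta-1}\|F\|\big)\le C\exp(-cL^{2\beta}\ell^{2\theta})\le C\exp(-c\Lambda^{-4\theta}).
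\]
The map $(z,p)\mapsto\varphi_\Lambda*f(z)$ has Lipschitz constant at most $\Lambda^{-C}\|F\|$, on a set of diameter at most $\Lambda^{-C}$ in a space of fixed finite dimension. A union bound over a net of $\Lambda^{-C'}$ points completes the proof.
\end{proof}

\subsection{Comparison with solutions}
\begin{proof}[Proof of Proposition \ref{prop:flux}]
Let $\Omega_n$ be the event that $\|Z\|_{C^{\beta+2\mu}}\le r_0^{-\mu}$ and that the conclusion of Lemma \ref{lem:hoeffding} holds for $F=E_{k+1}$ whenever $k<n$ and $\ell_k\le r_0$. Its complement has probability at most $C\exp(-r_0^{-\theta})$. By Fatou's lemma the same is true of $\limsup_n\Omega_n$, and we fix a path in this event.

Let $Q_r(z_0)$ be flat for $u$, and put $U_k=\{z:Q_{2R_k}(z)\subset Q_{0.9r}(z_0)\}$. On $\Omega_n$, both \eqref{noise} and \eqref{cancel} hold at all points of $U_k$ for $k<n$.

\textbf{Step 1}: The effective equation.

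We claim that, for large $n$ such that $\Omega_n$ occurs,
\begin{equation}\label{eff}
e_k:=\sup_{U_k}\big|J_k-a(u_k)\nabla u_k-E_k\{u_k\}\big|\le2\ell_k^{\mu/2}\qquad(k\le n).
\end{equation}
The linear theory applied to $u-W$ gives $\nabla u\in L^q(Q_{0.9r}(z_0))$ for all $q<\infty$. Hence
\[
e_n\lesssim\ell_n^\beta\sup_{z\in U_n}\fint_{Q_{2\ell_n}(z)}|\nabla u|\le C_u\ell_n^{\beta/2},
\]
which is \eqref{eff} for $k=n$ if $n$ is large. The constant $C_u$ affects only the choice of $n$.

Assume \eqref{eff} for $k+1$, and translate a given point of $U_k$ to the origin. Put $c=u_k(0)$, $p=p_c$, $y=u_{k+1}-c$ and $w=u_k-c=\varphi_\Lambda*y$. Then $w\in\mathcal B_k$, and $y$ is admissible on $Q_{R_k}\subset U_{k+1}$. By \eqref{taylor},
\begin{equation}\label{Jg}
|J_{k+1}-A\nabla y-g(y)|\le e_{k+1}+\Lambda\quad\text{on }Q_{3R_k/4}.
\end{equation}
Therefore $\cH_Ay=\xi_{k+1}+\div g(y)+\div g'+f'$ with $|g'|+|f'|\lesssim1$; the terms $g'$ and $f'$ contain the contributions of $\Phi$ and $\phi$. By \eqref{param},
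\[
y=y^0+\Gamma*\div g(y)+\Gamma*(\div g'+f')+(y-S_{\ell^2}*y)+(S_{\sigma_k}-S_{\sigma_k}*\varphi_\Lambda)*y .
\]
In the norm $\tn\cdot$ the last three terms are $O(|\log\Lambda|)$, $O(\ell^\beta)$ and $O(\sigma_k^{-1}(\Lambda/\sigma_k)^M)$, respectively. So Lemma \ref{lem:kernel} and \eqref{g} give
\[
\tn{y-y^{i+1}}\lesssim|\log\Lambda|\,\big(\Lambda^\mu\tn{y-y^i}+1\big).
\]
Since $\tn{y-y^0}\le\ell^{-1}$, after $M$ steps we obtain
\begin{equation}\label{yY}
\tn{y-Y}\lesssim|\log\Lambda|\quad\text{on }Q_{R_k/4}.
\end{equation}
Now $E_k\{u_k\}(0)=(\varphi_\Lambda*g(Y))(0)$ and $J_k=\varphi_\Lambda*J_{k+1}$. Convolving \eqref{Jg} with $\varphi_\Lambda$ and using \eqref{g} and \eqref{yY}, we get
\[
e_k\le Ce_{k+1}+C\Lambda^\mu|\log\Lambda|\le2\Lambda^{\mu/2}.
\]
This proves \eqref{eff}. Since $n$ can be taken arbitrarily large, we have for every $k$
\begin{equation}\label{Jk}
|J_k-a(u_k)\nabla u_k|\le2\ell_k^{\gamma-1},\qquad|J_k|\lesssim\ell_k^{\beta-1}\quad\text{on }U_k .
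\end{equation}

\textbf{Step 2}: Proof of (a).

Let $m$ be the first index with $\ell_m\le r^{1+\mu/2}$. For small $\bar r$ we have $\ell_m\ge r^{1+3\mu/4}$ and $Q_{3r/4}(z_0)\subset U_m$. Let $[\psi]_1=1$ and $\psi'=\mathbf 1_I\psi$. Then $|\psi'|\le r$ and $\|\psi'(\cdot+h)-\psi'\|_{L^1}\lesssim|h||Q_r|$ for $|h|\le r$. Moving the kernel in $J_{i+1}-J_i=J_{i+1}-\varphi_{\ell_i}*J_{i+1}$ to $\psi'$ gives
\begin{equation}\label{tele}
\Big|\int(J-J_k)\cdot\psi'\Big|\lesssim|Q_r|\sum_{i\ge k}\ell_i\ell_{i+1}^{\beta-1}\lesssim|Q_r|\,\ell_k^{\beta-\kappa}\qquad(k\ge m).
\end{equation}
Use this with $k=m$, then \eqref{Jk}, and integrate by parts in the term containing $\nabla(u_m-u)$. The left-hand side of \eqref{lin} is then at most
\[
C|Q_r|\big(\ell_m^{\beta-\kappa}+r\ell_m^{\gamma-1}+r^{1+\beta}\ell_m^{\beta-1}+\ell_m^\beta\big)\le C|Q_r|\,r^{\beta+\mu^2}.
\]
As $\kappa<\mu^2$, this proves (a).

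\textbf{Step 3}: Proof of (b).

In this step constants may depend on $\Theta$. Choose $j$ with $\sigma_{j+1}<\eps\le\sigma_j$. Then $\ell_j\le\eps^{1/(1+\kappa)}$, and $j\ge m$ because $\eps\le r^{3/2}$. With $Y$ and $g$ from level $j$, and $Y^\eps=\Theta_\eps*Y$, define
\begin{align*}
O_j&=a(u^\eps)\nabla u^\eps-\Theta_\eps*J_{j+1},&O_k&=\varphi_{\ell_k}*O_{k+1},\\
F_j&=\big[(p(Y^\eps)-A)\nabla Y^\eps-\Theta_\eps*g(Y)\big](0),&F_k&=\mathcal T_kF_{k+1}\qquad(k<j).
\end{align*}
The $F_k$ are $k$-functionals and do not depend on $u$. We add to the definition of $\Omega_n$ the conclusion of Lemma \ref{lem:hoeffding} for the $F_{k+1}$ with $\ell_k\le r_0$. By \eqref{g} and \eqref{contract},
\[
\|F_k\|\le b_k\ell_k^{\beta-1},\qquad b_k=C^{j-k+1}\ell_j^{\mu/2}.
\]
Put $\eta_k=\sup_{U_k}|O_k-F_k\{u_k\}|$. By the vanishing moments, $u^\eps-\Theta_\eps*u_{j+1}$ and its gradient are $O(\ell_{j+1}^9)$. Hence \eqref{taylor}, \eqref{Jg}, \eqref{yY} and the Lipschitz bounds leading to \eqref{g} give $\eta_j\lesssim\ell_j^{\mu/2}$. For $k<j$, \eqref{cauchy}, \eqref{taylor} and \eqref{yY} give $\eta_k\lesssim\eta_{k+1}+b_{k+1}|\log\ell_k|$. Since $C^j$ is bounded by a power of $|\log\ell_j|$, we conclude that
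\[
|O_k|\lesssim\eps^{\mu/4}\ell_k^{\beta-1}\quad\text{on }U_k\qquad(m\le k\le j).
\]
Telescoping as in \eqref{tele} and using $r\ell_m^{\beta-1}\le1$ yields $|\int O_j\cdot\psi|\lesssim\eps^{\mu/4}|Q_r|$. Finally, by \eqref{Jk} and \eqref{tele},
\[
\Big|\int(\Theta_\eps*J_{j+1}-J)\cdot\psi\Big|\lesssim|Q_r|\big(\eps\ell_{j+1}^{\beta-1}+\ell_{j+1}^{\beta-\kappa}\big)\lesssim\eps^{\mu/4}|Q_r| .\qedhere
\]
\end{proof}

\section{Energy estimates at a solution-dependent scale}\label{sec:energy}

This section is deterministic. Fix a $(\beta,r_0)$-good path and an energy solution $u$ on a subinterval of $[0,T]$. All cubes lie in the domain of $u$. Put
\[
\nu=\kappa/(d+9),\qquad\delta=r_0^{\nu\beta},\qquad\beta^+=\frac{\beta+\nu\beta}{1+\nu\beta}>\beta .
\]
We decrease $\bar r$, depending on the data, so that $\delta$ is as small as needed.

Let $X$ solve $\partial_tX-\Delta X=\xi+\div\Phi(u)+\phi(u)$ with $X(0)=0$, where $\Phi(u)$ and $\phi(u)$ are extended by zero. Then $\|X\|_{C^{\beta+2\mu}}\le2r_0^{-\mu}$, and hence
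\begin{equation}\label{X}
[X]_{\beta,Q_r(z)}\le4r^\mu\le1\qquad(r\le r_0).
\end{equation}
Also $\nabla X\in L^q(D)$ for all $q<\infty$, without a uniform bound. The function $v=u-X$ solves
\[
\partial_tv=\div\cJ,\qquad\cJ=a(u)\nabla u-\nabla X .
\]
If $r\le r_0$ and $[v]_{\beta,Q_r(z)}\le1$, then $Q_r(z)$ is flat. With $A=a(u(z))$, \eqref{lin} and \eqref{X} give
\begin{equation}\label{H}
\Big|\int_I\int(\cJ-A\nabla v)\cdot\psi\Big|\le2r^{\beta+\kappa}|Q_r|\,[\psi]_1 .
\end{equation}

\subsection{Smoothing of the solution}
\begin{lemma}\label{lem:caloric}
If $r\le r_0$ and $[v]_{\beta,Q_r(z)}\le1$, there is a smooth $h$ such that on $Q_{r/4}(z)$
\[
|v-h|\lesssim r^{\beta+\nu\beta},\qquad[h]_1+r|\partial_th|+r[\nabla h]_1\lesssim r^{\beta-1}.
\]
Moreover, $[u]_{\beta^+,Q_{r/2}(z)}\le C(r)$.
\end{lemma}

\begin{proof}
Rescale the cube to $Q_1$ and divide $v-v(z)$ by $r^\beta$. Put $s=r^\nu$ and $h=\varphi_s*v$, so that $|v-h|\lesssim s^\beta$. By \eqref{H}, the function $\cH_Ah=\varphi_s*\div(\cJ-A\nabla v)$ and its derivatives of order at most two in $(t,x)$ are $O(r^\kappa s^{-d-8})=O(1)$ on $Q_{1/3}$. Interior estimates give the bounds on $h$.

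Applying this to cubes of radius $r'\le r/2$ centred in $Q_{r/2}(z)$ shows that increments of $v$ over the distance $(r')^{1+\nu\beta}$ are $O((r')^{\beta+\nu\beta})$. Since $\beta^+\le\beta+\mu$, the last claim follows.
\end{proof}

Let $U=(t_1,t_2)\times B$ be either a cube of radius at most $r_0$ or a slab, that is, $B=\T^d$. For $z\in U$ put
\[
\dd(z)=r_0\wedge\dist(z,\partial U),\qquad\rho(z)=\sup\big\{s\le\dd(z)/100:[v]_{\beta,Q_s(z)}\le1\big\},
\]
with $\sup\emptyset=0$. The function $\rho$ is $1$-Lipschitz. Whitney's construction gives points $z_i$ with $\rho_i=\rho(z_i)>0$ such that the cubes $Q^i=Q_{\rho_i/4}(z_i)$ cover $\{\rho>0\}$ with bounded overlap. It also gives a partition of unity $\chi_i\in C_c^\infty(Q^i)$ with $|\partial_t^j\nabla^k\chi_i|\lesssim_{j,k}\rho_i^{-2j-k}$. Let $h_i$ be given by Lemma \ref{lem:caloric} for $Q_{\rho_i}(z_i)$. Define
\[
\bar v=\sum_i\chi_ih_i\ \text{ on }\{\rho>0\},\qquad\bar v=v\ \text{ elsewhere},\qquad w=v-\bar v .
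\]
On each $Q^i$ we have
\begin{equation}\label{vbar}
|w|\lesssim\delta\rho^\beta,\qquad[\bar v]_1+\rho|\partial_t\bar v|+\rho[\nabla\bar v]_1\lesssim\rho^{\beta-1}.
\end{equation}
With $A_i=a(u(z_i))$, write $\cJ-a(u)\nabla\bar v=(\cJ-A_i\nabla v)+A_i\nabla w+(A_i-a(u))\nabla\bar v$. Then \eqref{H} and \eqref{vbar} give, for all $\psi$ and all time intervals $I$,
\begin{equation}\label{flux}
\Big|\int_I\int(\cJ-a(u)\nabla\bar v)\cdot\chi_i\psi\Big|\lesssim\delta\rho_i^{\beta-1}|Q^i|\big(\|\psi\|_{L^\infty(Q^i)}+\rho_i[\psi]_{1,Q^i}\big).
\end{equation}

Define the excess by $\Ex(z,r)=r^{-\beta}\inf_c\fint_{Q_r(z)}|v-c|$. For a constant $\eps_0\in(0,1)$, to be fixed in terms of the data, consider the statement
\begin{equation}\label{R}\tag{$\mathrm R_r$}
\Ex(z,r)\le\eps_0\quad\Longrightarrow\quad[v]_{\beta,Q_{r/4}(z)}\le1\qquad\text{for all }z .
\end{equation}
A \emph{weight} is a pair of smooth functions $\zeta,\zeta_1\ge0$ on $\overline U$ with the following properties. The function $\zeta$ is positive in $U$ and vanishes on $\partial B$, and $\int_U\zeta^2\dd^{2\beta-2}<\infty$. On each $Q_{\dd(z)/4}(z)$ both functions are comparable to their values at $z$, and
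\[
\dd[\zeta^2]_1\lesssim\zeta^2,\qquad|\nabla\zeta^2|+\dd[\nabla\zeta^2]_1\lesssim\zeta\zeta_1,\qquad|\partial_t\zeta^2|\lesssim\zeta_1^2 .
\]

\begin{lemma}\label{lem:coarse}
Suppose that \eqref{R} holds for all $r\le\sup\dd/10$. Then $\rho>0$ almost everywhere and $\nabla\bar v\in L^2_{\rm loc}(U)$. If $s\ge\rho(z)$ and $Q_{3s}(z)\subset U$, then
\begin{equation}\label{poincare}
\Ex(z,s)\lesssim s^{1-\beta}\fint_{Q_{3s}(z)}\big(|\nabla\bar v|+\delta\rho^{\beta-1}\big).
\end{equation}
For every weight, and also with $v-c$ in place of $v$,
\begin{multline}\label{energy}
\sup_t\int_B\zeta^2|v|^2+\int_U\zeta^2\big(|\nabla\bar v|^2+\rho^{2\beta-2}\big)\\
\lesssim\int_B(\zeta^2|v|^2)(t_1)+\sup_t\int_B\zeta^2\dd^{2\beta}+\int_U\Big(\zeta^2\dd^{2\beta-2}+\zeta_1^2\big(|v|^2+\dd^{2\beta}\big)\Big).
\end{multline}
The constant and the required smallness of $\delta$ depend on $\eps_0$ and on the constants of the weight.
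\end{lemma}

\begin{proof}
\textbf{Step 1}: Qualitative bounds.

If $0<\rho(z)<\dd(z)/100$, then $[v]_{\beta,Q_{2\rho(z)}(z)}>1$, and so by hypothesis
\begin{equation}\label{stop}
\Ex(z,8\rho(z))>\eps_0 .
\end{equation}
If $\rho(z)=0$, then $\Ex(z,s)>\eps_0$ for all small $s$. The usual parabolic Poincar\'e inequality reads $\Ex(z,s)\lesssim s^{1-\beta}\fint_{Q_s(z)}(|\nabla v|+|\cJ|)$. With the parabolic maximal operator $\mathcal M$ it follows that
\[
\zeta\rho^{\beta-1}\lesssim\zeta\dd^{\beta-1}+\mathcal M\big(\mathbf 1_U\zeta(|\nabla v|+|\cJ|)\big)\in L^2(U).
\]
So $\rho>0$ almost everywhere. By \eqref{vbar}, the series $w=\sum_i\chi_iw$ converges in $L^2_{\rm loc}$ together with its gradient. Hence $\nabla\bar v\in L^2_{\rm loc}(U)$.

\textbf{Step 2}: The Poincar\'e inequality.

Let $m(t)$ be the average of $v(t)$ against a normalised bump function $\eta(x)$ adapted to $Q_s(z)$. On this cube $\rho\le2s$, so $|w|\lesssim\delta s\rho^{\beta-1}$. The spatial Poincar\'e inequality for $\bar v$ therefore bounds $s^{-\beta}\fint_{Q_s(z)}|v-m(t)|$ by the right-hand side of \eqref{poincare}. Next, $m(t')-m(t)=-\int_t^{t'}\int\cJ\nabla\eta$. Every $Q^i$ that meets $Q_s(z)$ has $\rho_i\le3s$ and lies in $Q_{3s}(z)$. Summing \eqref{flux} over these cubes gives the same bound for $s^{-\beta}|m(t')-m(t)|$. This proves \eqref{poincare}.

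Combine \eqref{poincare} for $s=8\rho(z)$ with \eqref{stop} and apply the maximal theorem. The term containing $\delta$ is finite by Step 1 and can be absorbed. We obtain
\begin{equation}\label{rho}
\int_U\zeta^2\rho^{2\beta-2}\lesssim\int_U\zeta^2\big(|\nabla\bar v|^2+\dd^{2\beta-2}\big).
\end{equation}

\textbf{Step 3}: The energy inequality.

On $\{\rho>0\}$ we have $\partial_tw=\div\cJ-\partial_t\bar v$. Test this equation with $\chi_i\zeta^2w$ on $U_t=(t_1,t)\times B$ and sum over $i$. The sums converge absolutely by \eqref{vbar} and Step 1, and the derivatives of the $\chi_i$ add up to zero. Subtracting the result from the energy identity for $v$ gives
\begin{multline*}
\frac12\int_B\big(\zeta^2(|v|^2-|w|^2)\big)(t)+\int_{U_t}\cJ\cdot\nabla(\zeta^2\bar v)\\
=\frac12\int_B(\zeta^2|v|^2)(t_1)+\int_{U_t}\Big(\frac12\partial_t\zeta^2\,(|v|^2-|w|^2)+\zeta^2w\cdot\partial_t\bar v\Big).
\end{multline*}
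Here $|w||\partial_t\bar v|\lesssim\delta\rho^{2\beta-2}$ and $|w|\lesssim\dd^\beta$. For $\psi=\nabla(\zeta^2\bar v)$, the bracket in \eqref{flux} is at most a constant times $\zeta^2\rho^{\beta-1}+\zeta\zeta_1(|v|+\dd^\beta)$, evaluated at any point of $Q^i$. So we may replace $\cJ$ by $a(u)\nabla\bar v$ at the cost
\[
C\delta\int_U\zeta^2\rho^{2\beta-2}+C\int_U\zeta_1^2\big(|v|^2+\dd^{2\beta}\big).
\]
Use ellipticity and Young's inequality, and take the supremum over $t$. By \eqref{rho} the terms containing $\delta$ can be absorbed, and \eqref{energy} follows.
\end{proof}

\subsection{Conclusion by induction on scales}
\begin{proposition}[$\eps$-regularity]\label{prop:eps}
There is $\eps_0>0$, depending only on the data, such that \eqref{R} holds for all $r\le r_0$.
\end{proposition}

\begin{proof}
For a suitable $\vartheta\le1/12$ we prove
\begin{equation}\label{Dr}\tag{$\mathrm D_r$}
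\Ex(z,r)\le\eps_0\quad\Longrightarrow\quad\Ex(z',\vartheta r)\le\eps_0\quad\text{for all }z'\in Q_{r/4}(z).
\end{equation}
If this holds for all radii up to $r$, then iteration and Campanato's characterisation give $[v]_{\beta,Q_{r/4}(z)}\le C_\vartheta\eps_0$. We choose $\eps_0=1/(2C_\vartheta)$, so that \eqref{R} follows.

\textbf{Step 1}: The induction step.

Suppose that \eqref{Dr} is known for all radii up to $r/2$. Then Lemma \ref{lem:coarse} applies to $U=Q_r(z)$. Let $\Ex(z,r)\le\eps_0$, let $c$ attain the infimum, and put $A=a(c+X(z))$. Rescale $U$ to $Q_1$ and replace $v$ by $r^{-\beta}(v-c)$. Then
\[
\fint_{Q_1}|v|\le\eps_0,\qquad\int_{Q_1}|a(u)-A|^2\lesssim r^\beta\le\delta^2 .
\]
Let $\varpi=(1-t^2)\prod_i(1-x_i^2)$ and use the weight $\zeta=\varpi^{d+2}$, $\zeta_1=\varpi^{d+1}$. The right-hand side of \eqref{energy} is at most $C(1+\|\zeta_1\bar v\|_{L^2}^2)$. By the parabolic Sobolev inequality, so is $\|\zeta\bar v\|_{L^q}^2$ for $q=2+4/d$. H\"older's inequality gives
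\[
\|\zeta_1\bar v\|_{L^2}\le\|\zeta\bar v\|_{L^q}^{\frac{d+2}{d+4}}\|\bar v\|_{L^1}^{\frac2{d+4}},
\]
and $\|\bar v\|_{L^1}\lesssim1$. Hence, with $K$ depending only on $\eps_0$ and the data,
\begin{equation}\label{K}
\int_{Q_{3/4}}\big(|\nabla\bar v|^2+\rho^{2\beta-2}\big)\le K .
\end{equation}

Let $h=\varphi_s*v$ with $s$ small. Where $\rho\ge2s$ we have $\Ex(\cdot,2s)\lesssim1$, and elsewhere \eqref{poincare} applies. Therefore
\[
\|v-h\|_{L^1(Q_{1/2})}\lesssim s^\beta\int_{Q_{0.6}}\Ex(\cdot,2s)\le C_Ks^\beta .
\]
Write $\cJ-A\nabla v=(\cJ-a(u)\nabla\bar v)+(a(u)-A)\nabla\bar v-A\nabla w$. By \eqref{vbar}, \eqref{flux} and \eqref{K}, we have $|\cH_Ah|\le C_K\delta s^{-d-4}$ on $Q_{1/2}$. The interior estimate
\[
[h]_{1,Q_{1/3}}\lesssim\|h\|_{L^1(Q_{1/2})}+\|\cH_Ah\|_{L^\infty(Q_{1/2})}
\]
now gives, for $z'\in Q_{1/4}$,
\[
\Ex(z',\vartheta)\le C_*\vartheta^{1-\beta}\eps_0+C_{K,\vartheta}\big(s^\beta+\delta s^{-d-4}\big).
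\]
The constant $C_*$ does not depend on $\eps_0$. Choose first $\vartheta$ with $C_*\vartheta^{1-\beta}\le1/2$, which fixes $\eps_0$ and $K$. Then choose $s$, and finally $\delta$. This proves \eqref{Dr}.

\textbf{Step 2}: The start of the induction.

We have $|\cJ-a(u)\nabla v|\lesssim|\nabla X|$. After the above rescaling, the $L^2(Q_1)$-norm of this term is at most $Cr^{1-\beta-(d+2)/q}\|\nabla X\|_{L^q(D)}$. For large $q$ this is below $\delta$ for all $r\le r_*$, where $r_*>0$ depends on $u$ and the path. For these radii Step 1 works with $\bar v=v$ and without $\rho$, using the classical Caccioppoli and Poincar\'e inequalities in place of Lemma \ref{lem:coarse}. None of the constants depends on $r_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Lemma \ref{lem:coarse} now applies to $U=D$ with $\zeta=1$ and $\zeta_1=0$. Near $t=0$ we have $\dd^{2\beta-2}=t^{\beta-1}$, which is integrable, and similarly near $t=T$. Hence
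\begin{equation}\label{global}
\sup_t\|v(t)\|_{L^2}^2+\int_D\big(|\nabla\bar v|^2+\rho^{2\beta-2}\big)\lesssim\cE:=\|u_0\|_{L^2}^2+r_0^{-2}.
\end{equation}
We claim that $\|w\|_{C^\beta}\lesssim1$. If $|z-z'|\le\rho(z)/100$, use $[v]_{\beta,Q_{\rho(z)}(z)}\le1$ and \eqref{vbar}. Otherwise $|w(z)|+|w(z')|\lesssim|z-z'|^\beta$. So the decomposition $u=\bar v+(w+X)$ gives \eqref{main} with $\mathcal X=C/r_0$. Take for $r_0$ the largest dyadic number below $\bar r$ for which the exceptional event in Proposition \ref{prop:flux}(a) does not occur. Then $\E\exp(\mathcal X^{\theta/2})\le C$.
\end{proof}

\section{Stochastic compactness argument}\label{sec:comp}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
The noises $W^n$ satisfy Assumption \ref{ass} with the same data.

\textbf{Step 1}: Tightness.

The bound \eqref{global} also holds for the construction on a slab $(s,t)\times\T^d$. Summing \eqref{flux} there gives, for $g\in C^2(\T^d;\R^N)$,
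\[
|\langle v(t)-v(s),g\rangle|\lesssim\|g\|_{C^2}\int_s^t\int\big(|\nabla\bar v|+\rho^{\beta-1}\big)\lesssim\|g\|_{C^2}|t-s|^{1/2}\cE^{1/2}.
\]
Together with Theorem \ref{thm:energy}, this shows that $u^n$ is bounded in probability in $L^\infty(0,T;L^2)$, $L^2(0,T;H^{\beta/2})$ and $C^{\beta/2}([0,T];H^{-d-2})$. Tightness follows from the Aubin--Lions and Arzel\`a--Ascoli theorems.

Fix a countable dense set of exponents in $(0,\alpha)$ that is closed under $\beta\mapsto\beta^+$. For each exponent the inverse radii $1/r_0^n$ from the proof of Theorem \ref{thm:energy} are tight. By Skorohod's theorem we may assume that, along a subsequence, they all converge almost surely and $(u^n,W^n)\to(u,W)$ almost surely. Then \eqref{main} follows from lower semicontinuity and Fatou's lemma. In particular $u$ is weakly continuous in $L^2$. The increments of $W$ after time $t$ are independent of $(u,W)|_{[0,t]}$, since this property passes to limits in law.

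\textbf{Step 2}: Identification of the limit.

Take $\beta\le1/2$, a deterministic $r_0\le\bar r$, and $\psi$ and $\Theta$ as in Definition \ref{def:sol}. Constants may depend on $\psi$ and $\Theta$. Let $\eps$ be small. We drop the index $n$ and work outside the two exceptional events of Proposition \ref{prop:flux}, with the Whitney cubes for $U=D$. By part (b) of that proposition,
\[
\sum_{\rho_i\ge\eps^{2/3}}\Big|\int\big(J-a(u^\eps)\nabla u^\eps\big)\cdot\chi_i\nabla\psi\Big|\lesssim\eps^\kappa\int_D\rho^{-1}\lesssim\eps^\kappa\cE .
\]
The union $V$ of the remaining cubes has $|V|\lesssim\eps^{4(1-\beta)/3}\cE$ by \eqref{global}. Since $J=\cJ+\nabla X$, estimates \eqref{flux} and \eqref{X} bound their contribution to $\int J\cdot\nabla\psi$ by
\[
C\int_V\big(|\nabla\bar v|+\rho^{\beta-1}\big)\lesssim|V|^{1/2}\cE^{1/2}.
\]
Since $|\nabla u^\eps|\lesssim|\Theta_\eps|*|\nabla\bar v|+\eps^{\beta-1}$, their contribution to $\int a(u^\eps)\nabla u^\eps\cdot\nabla\psi$ is at most $C|V|^{1/2}\cE^{1/2}+C\eps^{\beta-1}|V|$. All these terms are $O(\eps^\kappa\cE)$.

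Let $\mathcal R_\eps(u,W)$ be the difference of the two integrals in \eqref{weak}. We have shown that
\[
\mathbb P\big(|\mathcal R_\eps(u^n,W^n)|>C\eps^\kappa\cE\big)\le C\exp(-r_0^{-\theta}).
\]
As $\mathcal R_\eps$ is continuous on the path space, the same bound holds for $(u,W)$. Letting $\eps\to0$ and then $r_0\to0$ proves \eqref{weak}.

\textbf{Step 3}: Partial regularity.

Fix an outcome for which the convergences of Step 1 hold, and an exponent $\beta$ in the countable set. Along a further subsequence the $1$-Lipschitz functions $\rho^n$ converge uniformly to some $\rho$. By \eqref{global} and Fatou's lemma, $\int_D\rho^{2\beta-2}<\infty$. The limit $u$ is locally in $C^\beta$ on $\{\rho>0\}$, so $\rho\le\dist(\cdot,\Sigma)$. Hence the $s$-neighbourhood of $\Sigma$ has measure $O(s^{2-2\beta})$, and $\Sigma$ has dimension at most $d+2\beta$. Let $\beta\to0$.

Suppose now that $u\in C^{\beta'}$ near $z$, and let $\beta<\beta'$ belong to the countable set. By \eqref{X} and convergence in $L^2(D)$, there is a small $r$ such that $v^n$ has $\Ex(z,r)\le\eps_0$ for all large $n$. Proposition \ref{prop:eps} and Lemma \ref{lem:caloric} show that these $u^n$ are bounded in $C^{\beta^+}$ near $z$. So $u\in C^{\beta^+}$ near $z$. The gain $\beta^+-\beta$ is positive and continuous on $(0,\alpha)$, so iteration gives
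\begin{equation}\label{unif}
\limsup_n\|u^n\|_{C^\beta(\mathcal K)}<\infty\quad\text{for all $\beta<\alpha$ and all compact }\mathcal K\subset D\setminus\Sigma .
\end{equation}
This implies the last assertion.
\end{proof}

\section{Uniqueness up to the first singularity}\label{sec:unique}

Our estimates hold for arbitrary non-symmetric systems. We can therefore apply them to the system solved by a solution together with a difference quotient.

\begin{lemma}\label{lem:short}
Let the path be $(\beta,r_0)$-good and $(\beta^+,r_0)$-good. Let $K\ge1$ and $\tau=(r_0/K)^{C_1}$, where $C_1$ is large and depends only on the data. Let $u$ be an energy solution on $[t_1,t_1+2\tau]$ with $[u(t_1)]_{\beta^+}\le K$. Then on $[t_1,t_1+\tau]\times\T^d$,
\[
|u-u(t_1)|\lesssim r_0^\beta,\qquad[u]_\beta+[u(t_1+\tau)]_{\beta^+}\le C(K,r_0).
\]
\end{lemma}

\begin{proof}
Let $r^2\le\tau$, $x_0\in\T^d$ and $c=v(t_1,x_0)$. Apply \eqref{energy} with exponent $\beta^+$ to $v-c$ on the slab $(t_1,t_1+2r^2)\times\T^d$, with the weight
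\[
\zeta(x)=\Big(1+(br)^{-2}\sum_i\sin^2\pi(x_i-x_{0,i})\Big)^{-d},\qquad\zeta_1=\frac\zeta{br}.
\]
The constants of this weight do not depend on $b\in[1,1/r]$. For a large constant $b$ the term $\int\zeta_1^2|v-c|^2$ can be absorbed. Since $[v(t_1)]_{\beta^+}\lesssim K/r_0$, we obtain
\[
\sup_t\int\zeta^2|v-c|^2\lesssim(K/r_0)^2r^{d+2\beta^+}.
\]
Put $z=(t_1+r^2,x_0)$. If $C_1$ is large, then $\fint_{Q_r(z)}|v-c|\le\eps_0r^\beta$. Proposition \ref{prop:eps} gives $[v]_{\beta,Q_{r/4}(z)}\le1$, and therefore $|v(z)-c|\lesssim r^\beta$. As $r$ and $x_0$ are arbitrary, the claims follow from these two bounds, the bound on $X$ and Lemma \ref{lem:caloric}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Use Skorohod's theorem as in Section \ref{sec:comp}, now for $(u^n,\tilde u^n,W^n,\tilde W^n)$. Choose $\beta$ in the countable set so small that $u_0\in C^{\beta^{++}}$. Lemma \ref{lem:short} with exponent $\beta^+$ bounds $u^n$ in $C^{\beta^+}$ on a random interval $[0,\tau_0]$, uniformly in $n$. Hence $\tau_*>0$. Together with \eqref{unif} we obtain
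\begin{equation}\label{bdd}
\limsup_n\sup_{t\le t_*}[u^n(t)]_{\beta^+}<\infty\qquad\text{for }t_*<\tau_* .
\end{equation}

\textbf{Step 1}: The doubled system.

Fix $c_0\in(0,1]$ with $2c_0\|\nabla a\|_\infty\le\lambda$. Let $\chi\colon\R^N\to[0,1]$ be smooth, equal to one on $\{|w|\le c_0\}$ and supported in $\{|w|\le2c_0\}$. For $\eta\in(0,1]$ put
\[
D_\eta f=\chi(w)\,\eta^{-1}\big(f(y+\eta w)-f(y)\big),
\]
and consider
\begin{align*}
\mathrm dy&=\big[\div\big(a(y)\nabla y+\Phi(y)\big)+\phi(y)\big]\d t+\mathrm dW^n,\\
\mathrm dw&=\big[\div\big(a(y+\eta w)\nabla w+(D_\eta a)\nabla y+D_\eta\Phi\big)+D_\eta\phi\big]\d t+\eta^{-1}\mathrm d(\tilde W^n-W^n).
\end{align*}
Let $\eta_n^2=\E\|\tilde W^n(1)-W^n(1)\|_{H^{\alpha-1}}^2+1/n$, so that $\eta_n\to0$. For $\eta\ge\eta_n$ this system satisfies Assumption \ref{ass} with ellipticity constant $\lambda/2$ and with data independent of $\eta$ and $n$. As long as $|w|\le c_0$, the function $y+\eta w$ solves \eqref{QL} with noise $\tilde W^n$.

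\textbf{Step 2}: Stability.

Fix $t_*<T$, $K\ge1$ and a small $r_0$. Let $\tau$ be given by Lemma \ref{lem:short} for the doubled system and the constant $K+1$; we may assume $t_*+2\tau\le T$. Put $t_i=i\tau$ and $\eta^{(i)}=C_2^i\eta_n$, with $C_2=C_2(K,r_0)\ge1$ to be chosen. For large $n$ we have $\eta^{(i)}\le1$ for all $i\le T/\tau$. Outside an event of probability
\[
p(K,r_0)\le C\tau^{-1}\exp(-r_0^{-c}),
\]
the noises of all the corresponding doubled systems are good for $\beta$ and $\beta^+$. Suppose that this is the case and that $[u^n(t)]_{\beta^+}\le K$ for $t\le t_*$. We show inductively that
\begin{equation}\label{ind}
\|\tilde u^n(t_i)-u^n(t_i)\|_{C^{\beta^+}}\le c_0\eta^{(i)}/2\qquad(t_i\le t_*).
\end{equation}

This is trivial for $i=0$. Given \eqref{ind}, put $\eta=\eta^{(i)}$. Take any energy solution $(y,w)$ of the doubled system on $[t_i,t_i+2\tau]$ that starts from $(u^n,(\tilde u^n-u^n)/\eta)(t_i)$. By Lemma \ref{lem:short} it is H\"older continuous on $[t_i,t_{i+1}]$, satisfies $|w|\le c_0$ there, and has $\|w(t_{i+1})\|_{C^{\beta^+}}\le C(K,r_0)$. So $y$ and $y+\eta w$ are H\"older continuous energy solutions of \eqref{QL} with the regular noises $W^n$ and $\tilde W^n$.

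By the linear gradient estimate, their gradients are bounded by a multiple of $(t-t_i)^{(\beta-1)/2}$, which is square integrable. The $L^2$-estimate for the difference of two solutions and Gronwall's lemma then give $y=u^n$ and $y+\eta w=\tilde u^n$ on $[t_i,t_{i+1}]$. This proves \eqref{ind} for $i+1$ if $C_2$ is large. It also shows that
\[
|\tilde u^n-u^n|\le C_2^{T/\tau}\eta_n\quad\text{on }[0,t_*]\times\T^d .
\]

\textbf{Step 3}: Conclusion.

Consider the event that the upper limit in \eqref{bdd} is less than $K$ and that $u\ne\tilde u$ on $[0,t_*]$. By Step 2 and Fatou's lemma its probability is at most $p(K,r_0)$. This tends to zero with $r_0$, because $\tau^{-1}$ is polynomial in $1/r_0$. Taking the union over integers $K$ and rational $t_*$ gives $u=\tilde u$ on $[0,\tau_*)$. Weak continuity extends the equality to $\tau_*$.
\end{proof}

\end{document}
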